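# The Hasse principle for random Fano complete intersections and del Pezzo surfaces, and weak approximation for random cubics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over every number field, 100% of Fano complete intersections of any multidegree satisfy the Hasse principle, and so do 100% of Fano cyclic covers of projective space. This includes del Pezzo surfaces of degrees 2, 3 and 4. Moreover, rational points are dense in the adelic points for 100% of quartic del Pezzo surfaces and for 100% of cubic hypersurfaces of each dimension at least 3.

## 1. Introduction

Fix a number field $k$ of degree $D$, with ring of integers $\mathcal O$. We consider two kinds of families of Fano varieties.

**Type I.** Here $f=(f_1,\dots,f_r)$ is a tuple of forms of degrees $d_i\ge2$ in $x_0,\dots,x_n$, and $X_f\subset\mathbb P^n$ is its zero locus. We assume $d:=\sum d_i\le n$ and $n-r\ge2$; the latter condition excludes only conics. Put $\iota=n+1-d$ and $\gamma=r$.

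**Type II.** Here $r=1$, $f$ is a form of degree $d$, and $X_f$ is the cover $w^m=f(x)$ of $\mathbb P^n$. We assume $m,n\ge2$, $m\mid d$ and $\iota:=n+1-d+d/m\ge1$. Put $\gamma=1-1/m$.

Let $V$ be the affine space of all $f$, and $N=\dim V$. For a vector $a$ over $k$, let $|a|$ be the largest of its Euclidean norms at the archimedean places. A property holds for *almost all* $f$ if it holds for a proportion $1-o(1)$ of the $f\in V(\mathcal O)$ with $|f|\le A$, as $A\to\infty$. Almost all $X_f$ are smooth.

Let $\operatorname{dist}_v(x,y)=\|x\wedge y\|_v/(\|x\|_v\|y\|_v)$ be the usual distance on $\mathbb P^n(k_v)$. In type II we apply it to the images of points in $\mathbb P^n$.

**Theorem 1.** *In every family of type I or II, almost all $X_f$ satisfy the Hasse principle.*

*More precisely, fix a finite set of places $S$, a number $\varepsilon>0$ and a function $h(A)\to\infty$. For almost all $f$ the following holds. For every $(P_v)\in X_f(\mathbb A_k)$ there is $P\in X_f(k)$ with $\operatorname{dist}_v(P,P_v)<\varepsilon$ for all $v\in S$, and with coordinates $x\in\mathcal O^{n+1}$ satisfying $|x|\le h(A)A^{\gamma/\iota}$.*

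**Corollary 2.** *(a) The Hasse principle holds for almost all del Pezzo surfaces of each of the degrees 2, 3 and 4, the only degrees in which it can fail.*

*(b) For each $n\ge4$, $X(k)$ is dense in $X(\mathbb A_k)$ for almost all intersections $X$ of two quadrics in $\mathbb P^n$.*

In Theorem 1 the exceptional set depends on $S$ and $\varepsilon$. For cubics we remove this dependence. Call a finite place $v$ *exceptional* for $f$ if some point of $X_f(k_v)$ reduces to a singular zero of $f$ modulo $v$. By [PS], this forces the discriminant of $f$ to have valuation at least 2 at $v$.

**Theorem 3.** *Consider cubic hypersurfaces $X_f\subset\mathbb P^n$.*

*(a) If $n\ge4$, then $X_f(k)$ is dense in $X_f(\mathbb A_k)$ for almost all $f$.*

*(b) Let $n=3$ and fix a finite set of places $S_0$. For almost all $f$, either $X_f(\mathbb A_k)=\emptyset$, or $X_f(k)$ is dense in the product of the $X_f(k_v)$ over all $v$ other than the exceptional places outside $S_0$.*

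We do not prove full weak approximation for almost all cubic surfaces, and we obtain no rate of convergence.

### Previous work

Poonen and Voloch [PV] conjectured that almost all Fano hypersurfaces over $\mathbb Q$ satisfy the Hasse principle. Browning, Le Boudec and Sawin [BLS] proved this except for cubic surfaces, and Browning and Zanoli [BZ] recently settled that case. Both papers obtain the height bound above. Local approximation conditions are studied in [DR]. All these results concern a single form over $\mathbb Q$.

For smooth intersections of two quadrics, the Hasse principle is known for $n\ge8$ [CSS], for $n=7$ [HB] and, very recently, for $n=6$ [TQ]. For $n=4,5$ the general results, due to Wittenberg [W] and Morgan–Skorobogatov [MS], assume finiteness of Tate–Shafarevich groups. Unconditional results, such as those in [HP], concern special families.

For general multidegree the circle method needs many variables. For smooth cubics over $\mathbb Q$ it gives weak approximation from dimension 7 on [Ho]. Swinnerton-Dyer [SD] proved that a smooth cubic surface with a rational point satisfies weak approximation away from some finite set of places.

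To my knowledge, outside these cases Theorem 1 is new when $r\ge2$, in type II, and when $k\ne\mathbb Q$. In particular, the results on del Pezzo surfaces of degrees 2 and 4, and Theorem 3 in low dimension, are new already over $\mathbb Q$.

### Method

We transfer the main idea of Simhi's work [Si] on squarefree values of random polynomials. One attaches to the random polynomial its vector $G$ of local data, and computes moments weighted by arbitrary functions of finitely many coordinates of $G$. A martingale over the primes then identifies the conditional moments given $G$. In [Si] this produces a random variance. Here it produces a random mean $\tau(G)$ for the number of points.

The use of a second moment is due to [BLS]. The restriction to points with balanced orthogonal lattice, and the first bound in Lemma 8, follow [Z] and [BZ]. For intersections of $r$ quadrics in $\mathbb P^{2r}$, including quartic del Pezzo surfaces, that bound saves nothing. However, weighted moments need only a qualitative saving, which the second part of Lemma 8 supplies. Theorem 3 combines Theorem 1 with chord and tangent constructions, in the spirit of [SD] and [K].

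### Two standard facts

Write $\mathbb F_v$ for the residue field at a finite place and $q_v=\#\mathbb F_v$. For $v\mid\infty$ put $D_v=[k_v:\mathbb R]$.

**(E)** (Ekedahl's sieve; see [BBL, §3].) Let $Y\subset\mathbb A^M_{\mathcal O}$ be closed, with generic fibre of codimension at least 2. The upper density of the $a\in\mathcal O^M$ that reduce into $Y(\mathbb F_v)$ for some $v$ with $q_v>z$ tends to 0 as $z\to\infty$.

**(B)** Let $\mathfrak a$ be a nonzero ideal, let $R_v>0$ for $v\mid\infty$, and put $\varrho=\prod R_v^{D_v}/\mathrm N\mathfrak a$. The box $\{|a_v|\le R_v\}$ contains $O(1+\varrho)$ elements of each class modulo $\mathfrak a$. If $\varrho<1$, it contains no nonzero element of $\mathfrak a$.

Indeed, nonzero elements of $\mathfrak a$ have norm at least $\mathrm N\mathfrak a$. This gives the second claim, and the first follows by subdividing the box.

## 2. The local model

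Normalise Haar measures so that each $\mathcal O_v$ has volume 1 and $\mathcal O$ has covolume 1 in $k_\infty=k\otimes\mathbb R$. Let $\mu$ be the product measure on
$$\Omega=\prod_{v\mid\infty}V(k_v)\times\prod_{v\nmid\infty}V(\mathcal O_v).$$
For $f\in V(\mathcal O)$ put $G(f)=((f/A)_{v\mid\infty},(f)_{v\nmid\infty})$. We regard functions on $\Omega$ as functions of $f$ through $G$, and write
$$\langle H\rangle=A^{-DN}\sum_{f\in V(\mathcal O)}H(f).$$
Lattice points equidistribute in residue classes. Hence, for $\Phi\in C_c(\Omega)$ and compact $\mathcal C\subset\Omega$,
$$\langle\Phi\rangle\to\int\Phi\,d\mu,\qquad \limsup_{A\to\infty}\langle 1_{\mathcal C}\rangle\le\mu(\mathcal C).\tag{1}$$

A *test function* is a product $\Phi=\prod_v\Phi_v$ of nonnegative functions, where $\Phi_v$ is smooth and compactly supported for $v\mid\infty$, locally constant and supported on $V(\mathcal O_v)$ for $v\nmid\infty$, and equal to $1_{V(\mathcal O_v)}$ for all but finitely many $v$.

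In type I put $\xi=x$ and $c(\xi)=0$. In type II put $\xi=(x,w)$ and $c(\xi)=w^m$. In both cases the equations are $f(x)=c(\xi)$. *In type I, omit all mention of $w$ and $W$ below.*

Fix a finite set $S$ containing the archimedean places. For $v\in S$, fix an open ball $U_v\subset\mathbb P^n(k_v)$ and a compact set $K_v\subset U_v$. For $v\notin S$ put $K_v=U_v=\mathbb P^n(k_v)$. Define the compact set
$$\mathcal K=\{G\in\Omega:\ \|G_v\|\le1\text{ for }v\mid\infty,\ \ X_{G_v}\text{ has a $k_v$-point over }K_v\text{ for all }v\}.$$

For an $n\times(n+1)$ matrix $L$, let $x(L)$ be its vector of signed maximal minors, so that $Lx(L)=0$. This is an $\mathrm{SL}_{n+1}$-equivariant map from matrices of rank $n$ onto nonzero vectors. In particular it is a submersion.

We choose probability measures $\nu_v=\rho_v(\xi)\,d\xi$ as follows.

* For finite $v$, let $\Xi_v$ be the set of integral $\xi$ with $x$ primitive and $[x]\in U_v$. Let $\nu_v$ be normalised Haar measure on $\Xi_v$.
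* For $v\mid\infty$, take a continuous probability density $\omega_v(L,w)$ with compact support in $\{\operatorname{rank}L=n,\ [x(L)]\in U_v\}$. Let $\nu_v$ be its image under $(L,w)\mapsto(x(L),w)$. Then $\rho_v$ is continuous and compactly supported. We take $\{\omega_v>0\}$ so large that $\rho_v(\xi)>0$ whenever $\|x\|=1$, $[x]\in K_v$, and $c(\xi)=f(x)$ for some $\|f\|\le1$.

Let $j\in\{1,2\}$, and let $\boldsymbol\xi=(\xi_1,\dots,\xi_j)$ have linearly independent $x$-parts. Evaluation at these vectors is a surjective linear map $\mathrm{ev}:V(k_v)\to k_v^{rj}$. The measure $\mathrm{ev}_*(\Phi_v\,df)$ has a continuous density. Let $I_v(\Phi_v;\boldsymbol\xi)$ be its value at $(c(\xi_i))_i$. This is continuous in $\boldsymbol\xi$. For finite $v$, abbreviate $I_v(\boldsymbol\xi)=I_v(1_{V(\mathcal O_v)};\boldsymbol\xi)$.

**Lemma 4.** *Let $\xi,\xi'$ have linearly independent $x$-parts $x,y$.*

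*(a) Let $v$ be finite and $\xi,\xi'\in\Xi_v$. Let $e$ be the least valuation of a coordinate of $x\wedge y$, and write $y\equiv ax \pmod{\mathfrak p_v^e}$. Then $I_v(\xi)=1$, and*
$$I_v(\xi,\xi')=q_v^{re}\cdot 1\big[c(\xi')\equiv a^dc(\xi)\bmod\mathfrak p_v^e\big].$$

*(b) For $b\in\mathcal O_v$, the set $\{w\in\mathcal O_v: w^m\equiv b\bmod\mathfrak p_v^e\}$ has measure at most $mq_v^{-e/m}$.*

*(c) If $v\mid\infty$ and $\|x\|\asymp\|y\|\asymp1$, then $I_v(\Phi_v;\xi)\ll1$ and $I_v(\Phi_v;\xi,\xi')\ll\operatorname{dist}_v(x,y)^{-rD_v}$.*

*Proof.* (a) After an integral change of basis, $x=(1,0,\dots,0)$ and $y=(a,g,0,\dots,0)$, where $v(g)=e$ and $a$ or $g$ is a unit. The values at $(x,y)$ of integral forms of degree $d_i$ are generated by $(1,a^{d_i})$ and the vectors $(0,a^{d_i-l}g^l)$ with $1\le l\le d_i$. They are therefore generated by $(1,a^{d_i})$ and $(0,g)$. This module has index $q_v^e$ in $\mathcal O_v^2$, and the values are uniformly distributed on it.

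(b) Factor $w^m-b=\prod(w-\alpha_i)$ over $\bar k_v$. Every solution satisfies $v(w-\alpha_i)\ge e/m$ for some $i$.

(c) For unit vectors,
$$\|x^{\otimes d_i}\wedge y^{\otimes d_i}\|^2=1-|\langle x,y\rangle|^{2d_i}\ge\operatorname{dist}_v(x,y)^2.$$
So the real Jacobian of $\mathrm{ev}$ is $\gg\operatorname{dist}_v(x,y)^{rD_v}$. For one point it is $\gg1$. ∎

**Lemma 5.** *There is a function $\tau\ge0$ on $\Omega$, square-integrable on compact sets and positive almost everywhere on $\mathcal K$, such that*
$$\int\Phi\,\tau^j\,d\mu=\lim_\Sigma\prod_{v\in\Sigma}\int I_v(\Phi_v;\boldsymbol\xi)\,d\nu_v^{\otimes j}\qquad(j=1,2)$$
*for every test function $\Phi$. Here the finite sets $\Sigma$ increase to the set of all places.*

*Proof.* Put $F=f(x)-c(\xi)$. Let $\tau_v(f)$ be the integral of $\rho_v$ against the Leray measure $|d\xi/dF|$ on the nonsingular part of $\{\xi:F=0\}$.

Consider the variety of $(f,\xi_1,\dots,\xi_j)$ with independent $x$-parts and $F(f,\xi_i)=0$ for all $i$. It is an affine bundle over an open subset of affine space, so it is smooth and irreducible. The locus where some $\xi_i$ is a singular zero is a proper closed subset, and so has measure zero. For fixed $f$, the pairs of nonsingular zeros with proportional $x$-parts also have measure zero. Integrating the Leray measure of this variety in the two possible orders gives
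$$\int\Phi_v\tau_v^j\,df=\int I_v(\Phi_v;\boldsymbol\xi)\,d\nu_v^{\otimes j}.\tag{2}$$

For $v\mid\infty$ this is finite by Lemma 4(c), since $r<n$. For finite $v$, the pairs with a given $e$ have $\nu_v^{\otimes2}$-measure $O(q_v^{-ne})$. So (2) is finite here too.

Let $v\notin S$. Either $n-r\ge2$, or we are in type II with $n=2$, in which case $m\le3$. In both cases Lemma 4(a),(b) gives
$$\int_{V(\mathcal O_v)}\tau_v=1,\qquad\int_{V(\mathcal O_v)}\tau_v^2=1+O(q_v^{-4/3}).$$
Thus the $\tau_v-1$, for $v\notin S$, are independent and centred, with summable variances. The partial products of $\prod_{v\notin S}\tau_v$ form an $L^2$-bounded martingale, and so converge almost everywhere and in $L^2$. Put $\tau=\prod_v\tau_v$. The formula follows from (2).

Both $\sum(\tau_v-1)$ and $\sum(\tau_v-1)^2$ converge almost everywhere. So, off a null set, $\tau$ vanishes only if some factor does. For almost every $G\in\mathcal K$, every $X_{G_v}$ is smooth of the expected dimension. It then has a nonsingular point $\xi$ with $\rho_v(\xi)>0$, whence $\tau_v(G_v)>0$. ∎

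## 3. Sampling rational points

Fix $t\ge1$ and put
$$B=(tA^\gamma)^{1/\iota},\qquad T=B^{1/n},\qquad W=(AB^d)^{1/m},\qquad Q=(A^rB^d)^D.$$
Limits are taken as $A\to\infty$ with $t$ fixed, and $A$ is assumed large. Implied constants may depend on the data of §2 and on $\Phi$. Dependence on $t$ is shown.

A *sample* is a pair $(L,w)$ with entries in $\mathcal O$ such that $\xi=(x(L),w)$ lies in $\Xi_v$ for all finite $v$, and such that the weight $\prod_{v\mid\infty}\omega_v(L/T,w/W)$ is positive. Let $M$ be the total weight.

The symbols $\mathbf P$ and $\mathbf E$ refer to independent samples $(L,w)$ and $(L',w')$, drawn with probability proportional to their weight. Write $x=x(L)$ and $y=x(L')$. At archimedean places, $I_v$ is always evaluated at the rescaled points $(x/B,w/W)$.

**Lemma 6.** *(a) We have $M\sim c_0(B^{n+1}W)^D=c_0t^DQ$, with $c_0>0$ independent of $t$. The law of $\xi$ at all places, rescaled at infinity, converges weakly to $\bigotimes_v\nu_v$.*

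*(b) Only $O(1)$ sample matrices $L$ have any given kernel.*

*Proof.* (a) Without the conditions at finite places, the rescaled pairs $(L,w)$ equidistribute as in (1). For $v\notin S$ the condition says that $L$ has rank $n$ modulo $v$. Matrices of smaller rank have codimension 2. So (E) lets us impose all the conditions at once, and the product $c_0$ of their densities is positive. By $\mathrm{SL}_{n+1}(\mathcal O_v)$-equivariance, a Haar-random $L$ of rank $n$ modulo $v$ gives a uniformly distributed primitive vector $x(L)$. Finally, $T^{n(n+1)}=B^{n+1}$.

(b) If $L$ and $L'$ have the same kernel, then $L'=gL$. The map $L:\mathcal O^{n+1}\to\mathcal O^n$ is surjective, so $g$ is integral. At each archimedean place, $L/T$ and $L'/T$ lie in a fixed compact set of matrices of rank $n$, so $g$ is bounded. ∎

When $x\wedge y\ne0$, let $\mathfrak g$ be the ideal generated by its coordinates. Put $\theta_v=\operatorname{dist}_v(x,y)$ and
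$$R=\prod_{v\mid\infty}\theta_v^{-rD_v}\prod_{v\nmid\infty}I_v(\xi,\xi').$$
Put $R=0$ when $x\wedge y=0$.

**Lemma 7.** *(a) For every nonzero ideal $\mathfrak a$ and all $\delta_v\in(0,1]$,*
$$\mathbf P\big(x\wedge y\ne0,\ \mathfrak a\mid\mathfrak g,\ \theta_v\le\delta_v\text{ for }v\mid\infty\big)\ll \mathrm N\mathfrak a^{-n}\prod_{v\mid\infty}\delta_v^{nD_v}.$$

*(b) With $\kappa=1/(5r)$, we have $\mathbf E R^{1+\kappa}\ll_t1$.*

*Proof.* (a) Fix $L$. Since $\ker L=kx$, the vector $Ly$ is nonzero, its coordinates lie in $\mathfrak g\subset\mathfrak a$, and $\|Ly\|_v\ll\delta_vTB$. By (B), the number of possibilities for $Ly$ is
$$\ll (TB)^{nD}\,\mathrm N\mathfrak a^{-n}\prod\delta_v^{nD_v}.$$
The vector $Ly$ determines $y$ modulo $\mathcal Ox$. Since $\|x\|_v\asymp\|y\|_v\asymp B$ for all $v\mid\infty$, this leaves $O(1)$ choices of $y$. By Lemma 6(b) there are then $O(1)$ choices of $L'$. The weights are bounded and $(TB)^n=B^{n+1}$, so (a) follows from Lemma 6(a).

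(b) By Lemma 4(a), $R\le \mathrm N\mathfrak g^r\prod\theta_v^{-rD_v}$. Split each $\theta_v$ dyadically and apply (a). The dyadic sums converge because $r(1+\kappa)<n$. What remains is $\sum_{\mathfrak g}\mathrm N\mathfrak g^{\,r(1+\kappa)-n}$, which converges if $n-r\ge2$.

Otherwise we are in type II with $n=2$ and $m\le3$. Then
$$W\asymp_tB^{3/(m-1)}\ge B^{3/2}=TB.$$
Since $\mathfrak g$ contains a nonzero coordinate of $Ly$, we have $\mathrm N\mathfrak g\ll_tW^D$. Given $L,L',w$, Lemma 4(a) shows that $R=0$ unless $w'^m$ lies in a specified class modulo $\mathfrak g$. By Lemma 4(b), the divisor bound and (B), this holds for $O_t(W^D\mathrm N\mathfrak g^{-1/4})$ values of $w'$. The sum becomes $\sum\mathrm N\mathfrak g^{\,\kappa-5/4}$, which converges. ∎

When $x\wedge y\ne0$, let $\Lambda=\{f\in V(\mathcal O):f(x)=f(y)=0\}$. Let $\eta A$ be its largest successive minimum as a $\mathbb Z$-lattice. Put $\eta=0$ when $x\wedge y=0$.

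**Lemma 8.** *We have $\eta\ll_t1$, and $\eta\to0$ in probability.*

*Proof.* Let $l_i$ and $l'_j$ be the linear forms given by the rows of $L$ and $L'$. In each degree at least 2, the multiples of the $l_il'_j$ by monomials span over $k$ the forms vanishing at $x$ and $y$. To see this, take $x,y$ to be the first two basis vectors. Every monomial other than a power of $X_0$ or $X_1$ is then divisible by some $X_aX_b$ with $a\ne0$ and $b\ne1$.

Multiplying these spanning forms by an integral basis of $\mathcal O$, we obtain
$$\eta A\ll T^2\asymp_t A^{2\gamma/(n\iota)}.$$
We always have $2\gamma\le n\iota$, and we are done if the inequality is strict. Equality occurs only in type I with all $d_i=2$ and $n=2r\ge4$.

In that case $\Lambda=\Lambda_0^r$, where $\Lambda_0$ is the lattice of quadratic forms vanishing at $x$ and $y$. Fix $\delta>0$, and suppose that the largest successive minimum of $\Lambda_0$ exceeds $\delta T^2$. It suffices to show that this has probability $o(1)$.

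By the transference theorem, there is a nonzero homomorphism $\chi:\Lambda_0\to\mathbb Z$ with $|\chi(g)|\ll|g|/(\delta T^2)$. Write $\chi=\operatorname{Tr}_{k/\mathbb Q}\circ\,\varphi$ with $\varphi$ a $k$-linear form, and put
$$C=(\varphi(l_il'_j))\in\operatorname{Mat}_n(k).$$
Then $C\ne0$, because the $l_il'_j$ span. For $b$ in an integral basis, $\operatorname{Tr}(bC_{ij})$ is an integer of size $O(1/\delta)$. So $C$ lies in a finite set independent of $A$.

Extend $\varphi$ to all quadratic forms. Then $C=LHL'^{\mathsf T}$, where $H=(\varphi(X_aX_b))$ is symmetric. Thus $(L,L')$ lies in the constructible set
$$Y_C=\{(L,L'):C=LHL'^{\mathsf T}\text{ for some symmetric }H\}.$$

We claim that $Y_C$ is not Zariski dense when $C\ne0$. A dense constructible set contains a dense open set. Hence the $C\in\operatorname{Mat}_n(\bar k)$ for which $Y_C$ is dense form a vector subspace. It is stable under $C\mapsto gCg'^{\mathsf T}$ for $g,g'\in\mathrm{GL}_n$, so it is zero or everything. In the second case $H\mapsto LHL'^{\mathsf T}$ would be surjective for generic $(L,L')$. But this map kills $xx^{\mathsf T}$ and $yy^{\mathsf T}$, so its rank is at most $\binom{n+2}2-2$. This is less than $n^2$ for $n\ge3$, which proves the claim.

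So $(L,L')$ is a zero of one of finitely many fixed nonzero polynomials. This has probability $o(1)$. ∎

**Lemma 9.** *Let $\Phi$ be a test function. For one sample,*
$$Q\,\langle\Phi\,1_{f(x)=c(\xi)}\rangle=\prod_vI_v(\Phi_v;\xi)+O_t(T/A).$$
*For two samples with $x\wedge y\neq0$,*
$$Q^2\langle\Phi\,1_{f(x)=c(\xi)}1_{f(y)=c(\xi')}\rangle=\prod_vI_v(\Phi_v;\xi,\xi')+O_t(\eta R).$$

*Proof.* We prove the second formula. The first is proved in the same way, since the lattice of forms vanishing at $x$ has successive minima $O(T)$.

By linearity, assume that the finite part of $\Phi$ is the indicator of $f_0+qV(\mathcal O)$, where $q$ is a positive integer. Put $\Lambda'=\mathrm{ev}(qV(\mathcal O))$ and $\mathbf c=(c(\xi),c(\xi'))$. Then
$$J:=\prod_{v\nmid\infty}I_v(\Phi_v;\xi,\xi')=q^{-DN}[\mathcal O^{2r}:\Lambda']\cdot1[\mathbf c\in\mathrm{ev}(f_0)+\Lambda'].$$
If $J=0$, there are no solutions $f$. Otherwise the solutions form a coset of $q\Lambda$ in the real affine space $\mathrm{ev}^{-1}(\mathbf c)$. Give this space the Leray measure $df/d\mathbf c$. Covolumes multiply in the exact sequence
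$$0\to q\Lambda\to qV(\mathcal O)\to\Lambda'\to0,$$
so $q\Lambda$ has covolume $1/J$. It has a fundamental domain of diameter $O(\eta A)$.

Since $\Phi_\infty$ is Lipschitz and $\eta\ll_t1$, the sum of $\Phi_\infty(f/A)$ over the coset is
$$J\Big(\int_{\mathrm{ev}^{-1}(\mathbf c)}\Phi_\infty(f/A)+O\big(\eta\operatorname{vol}\{f\in\mathrm{ev}^{-1}(\mathbf c):|f|\ll_tA\}\big)\Big).$$
After rescaling, the integral equals $A^{DN}Q^{-2}\prod_{v\mid\infty}I_v(\Phi_v;\xi,\xi')$. By Lemma 4(c), the volume is $\ll_tA^{DN}Q^{-2}\prod\theta_v^{-rD_v}$. Finally, $J\le\prod_{v\nmid\infty}I_v(\xi,\xi')$. ∎

## 4. Weighted moments and the proof of Theorem 1

Define
$$Z(f)=Q\cdot\mathbf P\big(f(x)=c(\xi)\big).$$
If $Z(f)>0$, then $X_f$ has a rational point over $\prod_{v\in S}U_v$ with $|x|\ll B$.

**Proposition 10.** *For every test function $\Phi$,*
$$\lim_{A\to\infty}\langle\Phi Z\rangle=\int\Phi\tau\,d\mu,\qquad \limsup_{A\to\infty}\langle\Phi Z^2\rangle\le\int\Phi\tau^2d\mu+O(t^{-D}).$$

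*Proof.* By Lemma 9, $\langle\Phi Z\rangle=\mathbf E\prod_vI_v(\Phi_v;\xi)+o(1)$. The factors outside a fixed finite set equal 1, and the others are bounded and continuous. Lemmas 6 and 5 give the first formula.

Expand $Z^2$ as a sum over pairs of samples. Given $f$ and one sample, Lemma 6(b) leaves $O(1)$ second samples that solve the equations and have $x\wedge y=0$. These pairs contribute $O(QM^{-1}\langle\Phi Z\rangle)$, whose upper limit is $O(t^{-D})$.

Put $H=\prod_vI_v(\Phi_v;\xi,\xi')$ if $x\wedge y\ne0$, and $H=0$ otherwise. By Lemma 9, the remaining pairs contribute $\mathbf EH+O_t(\mathbf E[\eta R])$. The error is $o(1)$ by Lemmas 7(b) and 8 and Hölder's inequality.

Let $\Sigma\supset S$ be a finite set containing all places on which $\Phi$ depends. Let $H_\Sigma$ be the partial product of $H$ over $\Sigma$. Then $H=H_\Sigma$ unless $\mathfrak g$ has a prime factor outside $\Sigma$. By Lemma 7(a), this has probability $O(\sum_{v\notin\Sigma}q_v^{-n})$. Since $H\ll R$, Lemma 7(b) gives, for every $u\ge1$,
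$$\mathbf EH\le\mathbf E\min(H_\Sigma,u)+O_t\Big(u^{-\kappa}+\Big(\sum_{v\notin\Sigma}q_v^{-n}\Big)^{\kappa/(1+\kappa)}\Big).$$
The function $\min(H_\Sigma,u)$ is bounded and continuous off a null set. By Lemma 6, its expectation converges to a limit that is at most $\prod_{v\in\Sigma}\int I_v(\Phi_v;\cdot)\,d\nu_v^{\otimes2}$. Let $A$, then $u$, then $\Sigma$ tend to infinity, and apply Lemma 5. ∎

*Proof of Theorem 1.* Fix a test function $\Phi\ge1_{\mathcal K}$ and a number $\delta>0$. Choose a finite real linear combination $\tau'$ of test functions with $\int\Phi(\tau-\tau')^2d\mu\le\delta^3$. Products of test functions are test functions. So expanding the square and using Proposition 10 and (1) gives
$$\limsup\langle\Phi(Z-\tau')^2\rangle\le\delta^3+O(t^{-D}),$$
with a constant independent of $\delta$ and $\tau'$.

If $Z(f)=0$, then either $\tau'\le\delta$ or $|Z-\tau'|>\delta$. The set $\mathcal K\cap\{\tau'\le\delta\}$ is compact, and its measure is at most $\mu(\mathcal K\cap\{\tau\le2\delta\})+\delta$. Hence (1) and Chebyshev's inequality give
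$$\limsup\langle1_{\mathcal K}1_{Z=0}\rangle\le\mu(\mathcal K\cap\{\tau\le2\delta\})+2\delta+O(t^{-D}\delta^{-2}).$$
By Lemma 5, the right side becomes arbitrarily small on taking $\delta$ small and then $t$ large.

If $|f|\le A$ and $X_f$ has an adelic point over $\prod_{v\in S}K_v$, then $G(f)\in\mathcal K$. Also $B=o(h(A)A^{\gamma/\iota})$ for each fixed $t$. So, with $o(A^{DN})$ exceptions, each such $X_f$ has a rational point of the required height over $\prod_{v\in S}U_v$.

To finish, enlarge $S$ to contain the archimedean places. For $v\in S$, cover $\mathbb P^n(k_v)$ by finitely many closed balls $K_v$ of radius $\varepsilon/3$. Take for $U_v$ the concentric open balls of radius $\varepsilon/2$, and apply the above to each of the finitely many choices. ∎

*Proof of Corollary 2.* Degrees 3 and 4 are of type I. Degree 2 is of type II, with $(n,m,d)=(2,2,4)$. This gives (a).

For (b), Theorem 1 lets us assume that $X$ is smooth and $X(k)\ne\emptyset$. If $n\ge5$, such an $X$ satisfies weak approximation [CSS]. If $n=4$, then $X(k)$ is dense in the Brauer–Manin set [SS]. Moreover, $\operatorname{Br}X$ consists of constants when the determinant quintic of the pencil is irreducible [W, Ch. 3]. This holds for almost all $f$ by Hilbert's irreducibility theorem. ∎

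## 5. Weak approximation for cubics

Now $f$ is a cubic form and $n\ge3$. Call $X=X_f$ *mild* if, geometrically, it is smooth or its only singularity is one ordinary node. A mild cubic is geometrically integral and normal, and has no triple point.

The discriminant hypersurface is irreducible, and its general member has exactly one node. So there is a closed $Y\subset V_{\mathbb Z}$, with generic fibre of codimension at least 2, outside which all cubics are mild.

If the node is $o=(1:0:\dots:0)$, then $f=X_0g_2+g_3$, where $g_i$ is a form of degree $i$ in $X_1,\dots,X_n$ and $g_2$ is nondegenerate. Moreover,
$$\{g_2=g_3=0\}\subset\mathbb P^{n-1}\text{ is smooth of codimension }2.\tag{3}$$
Indeed, a point $u$ of this scheme with $\nabla g_3(u)=-s\nabla g_2(u)$ would give a second singular point $(s:u)$ of $X$.

### 5.1. A universal parametrisation

For zeros $x,y$ of $f$ and an alternating matrix $\Theta$, put
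$$x\circ y=(\nabla f(y)\cdot x)\,x-(\nabla f(x)\cdot y)\,y,$$
$$\operatorname{tn}(x,\Theta)=f(u)\,x-(\nabla f(u)\cdot x)\,u,\qquad u=\Theta\nabla f(x).$$
Both are zeros of $f$. They give the third point on a chord and on a tangent line respectively. If $\nabla f(x)\ne0$, then $u$ ranges over the whole tangent hyperplane.

Call $x,y$ *transversal* if both coefficients in $x\circ y$ are nonzero. Equivalently, their line meets $X$ in exactly three distinct points. These points are then smooth.

Let $X$ be mild and $z$ a smooth point, in characteristic 0. The set $O_z$ of points transversal to $z$ is open and dense. Indeed, $\nabla f(z)\cdot a$ and $\nabla f(a)\cdot z$ are nonzero forms in $a$ of degree less than 3, the second because $X$ is not a cone. The map $a\mapsto z\circ a$ is an involution of $O_z$.

The next map is a variant of Kollár's construction [K]. Take a zero $x$ and an arbitrary vector $y$. Put $a=\nabla f(x)\cdot y$ and $b=\nabla f(y)\cdot x$, and let $\alpha,\alpha'$ be the two roots of $\alpha^2+b\alpha+af(y)=0$. Then $s=\alpha x+ay$ is a zero of $f$. Put
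$$p=\operatorname{tn}\big(\operatorname{tn}(s,\Theta_1+\alpha\Theta_2),\,\Theta_3+\alpha\Theta_4\big),$$
and define $s',p'$ likewise with $\alpha'$. The vector
$$\psi_0=(\alpha-\alpha')\,(p\circ p')$$
is symmetric in $\alpha,\alpha'$. It is therefore a polynomial over $\mathbb Z$ in $f$, $x$ and the parameters $\sigma=(y,\Theta_1,\dots,\Theta_4)$. With independent parameters, define
$$\psi_{i+1}(f,x;\sigma,\sigma')=\psi_i(f,x;\sigma)\circ\psi_i(f,x;\sigma')\qquad(i=0,1,2).$$

**Lemma 11.** *Let $X$ be mild in characteristic 0, and let $x$ be a smooth point. As rational maps from their parameter spaces to $X$, all the $\psi_i$ are dominant. On a suitable dense open set, $\psi_1$ is smooth with geometrically integral general fibre.*

*Proof.* We may work over $\mathbb C$.

*Dominance.* We use [K, Proposition 14]: on a normal cubic hypersurface without triple points, the tangent hyperplane section $C_s$ at a general point $s$ is irreducible with a double point at $s$. Such a $C_s$ is reduced, and the values of $\operatorname{tn}(s,\cdot)$ are dense in it.

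Let $s$ lie in a dense open set where this holds. Since $s\in C_s$, a general $p\in C_s$ lies in that open set too. As $p$ is smooth on $C_s$ and singular on $C_p$, we have $C_p\ne C_s$. The closure of the values of $\operatorname{tn}(\operatorname{tn}(s,\cdot),\cdot)$ is irreducible. It contains these $C_p$, hence these points $p$, and hence $C_s$. It thus contains two distinct prime divisors, so it equals $X$.

Take $y$ to be a general point of $X$. Then $\alpha\ne\alpha'$, and $s,s'$ are the points $y$ and $x\circ y$, each of which is general. The matrices defining $p$ and $p'$ vary independently, so the pairs $(p,p')$ are dense in $X\times X$. Hence $\psi_0$ is dominant, and so are the other $\psi_i$.

*The smooth locus of $X$ has no nontrivial connected finite étale cover.* For smooth $X$ this is Lefschetz's theorem. In the nodal case, $X\cap\{g_2\ne0\}$ is isomorphic to the complement of a smooth quadric in $\mathbb P^{n-1}$, whose fundamental group is $\mathbb Z/2$. Its only nontrivial cover is given by $\sqrt{g_2/X_1^2}$. By (3), $g_2$ has a simple zero along some prime divisor of $X$, and the cover ramifies there.

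*The fibres of $\psi_1$.* Let $P_0$ be a dense open set of parameters on which $\psi_0$ is a smooth morphism to the smooth locus of $X$. Restrict $\psi_1$ to the pairs in $P_0^2$ with transversal images. It is smooth there. Its fibre over $z$ is the fibre product over $O_z$ of the maps $\sigma\mapsto\psi_0(\sigma)$ and $\sigma'\mapsto z\circ\psi_0(\sigma')$. This fibre is smooth over $O_z$, so it is integral provided its generic fibre over $O_z$ is.

Let $K=\mathbb C(X)$. Let $E/K$ be the Galois closure of the algebraic closure of $K$ in $\mathbb C(P_0)$, and let $E_z$ be its pullback under $a\mapsto z\circ a$. The field $\mathbb C(P_0)$ is regular over that algebraic closure. So it suffices to show that $E$ and $E_z$ are linearly disjoint, that is, $E\cap E_z=K$.

Choose a smooth point $a_i$ of $X$ on each prime divisor where $E$ ramifies. The map $z\mapsto z\circ a_i$ is birational. So, for general $z$, each $a_i$ lies in $O_z$, and $z\circ a_i$ lies outside the branch locus of $E$. Then $E$ and $E_z$ have no common branch divisor. By purity of the branch locus, $E\cap E_z$ is étale over the smooth locus of $X$. Therefore it equals $K$. ∎

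Finally, introduce scalar parameters $\beta\ne0$ and $\beta'$ and one more matrix $\Theta$, and put
$$\Gamma(f,x;\beta,\beta',\Theta,\sigma)=\psi_3\big(\beta f,\ \beta'\operatorname{tn}(x,\Theta);\ \sigma\big).$$
For smooth $X$ over $k_v$ and $x\in X(k_v)$, let $\mathcal R_v(x)\subset X(k_v)$ be the set of points given by nonzero values of $\Gamma$ at parameters in $k_v$. Because of $\beta$ and $\beta'$, this set is unchanged when $f$ or $x$ is rescaled.

Since $X$ contains no hyperplane, $\operatorname{tn}(x,\Theta)\ne0$ for some $\Theta$. So Lemma 11 shows that $\Gamma(f,x;\cdot)$ is dominant for every $x$.

### 5.2. Large places

**Lemma 12.** *Let $v$ have residue characteristic sufficiently large in terms of $n$. Suppose that $f\in V(\mathcal O_v)$, that $X$ is smooth over $k_v$, and that the reduction $\bar f$ lies outside $Y$. Then, for every $x\in X(k_v)$, the set $\mathcal R_v(x)$ contains all points with smooth reduction. If $n\ge4$, it equals $X(k_v)$.*

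*Proof.* Bars denote reduction, and $o$ is the node of $\bar X$ if there is one.

*Step 1: moving $x$ to a point with smooth reduction.* Take $x$ primitive. Its tangent hyperplane reduces to a hyperplane $\bar H$ through $\bar x$.

If $\bar x=o$, then $\nabla\bar f(u)\cdot\bar x$ is a quadratic form in $u$ of rank $n\ge3$. Choose $\bar u\in\bar H$ at which it does not vanish. If $\bar x$ is smooth, choose $\bar u\in\bar H$ with $\bar f(\bar u)\ne0$, and off the line $\bar xo$ if there is a node.

Lift $\bar u$ to the tangent hyperplane. In both cases the resulting vector $x_1=\operatorname{tn}(x,\Theta)$ is primitive and does not reduce to $o$. Below, $\psi_i$ means $\psi_i(f,x_1;\cdot)$.

*Step 2: points with smooth reduction.* Consider the following assertion about a field $\mathbb F$.

> For every $\bar f\notin Y(\mathbb F)$ and all smooth $\mathbb F$-rational zeros $\bar x_1,\bar z$, there are transversal $\mathbb F$-points $\bar a,\bar b$ with $\bar a\circ\bar b=\bar z$ projectively, each of which is a value of $\psi_1$ at an $\mathbb F$-rational parameter where the map to projective space has differential of rank $n-1$.

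By Lemma 11, this holds in any field of characteristic 0 over which every geometrically integral variety has a point. Indeed, choose a general $\mathbb F$-point $\bar a\in O_{\bar z}$, and then points in the fibres over $\bar a$ and $\bar z\circ\bar a$.

By Lang–Weil, a nonprincipal ultraproduct of finite fields whose characteristics tend to infinity is such a field [Ax]. The assertion is first-order, so it holds in all finite fields of sufficiently large characteristic.

Let $z\in X(k_v)$ have smooth reduction, and apply the assertion to $\mathbb F_v$. Lift $\bar a$ to $a\in X(k_v)$ and put $b=z\circ a$, which lifts $\bar b$. By Hensel's lemma, $a$ and $b$ are values of $\psi_1$. So $z=a\circ b$ is a value of $\psi_2$.

This applies to every point with smooth reduction. Hence the third point on the chord through any two transversal points with smooth reduction is a value of $\psi_3$. In particular, $z=a\circ b$ is a value of $\psi_3$.

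*Step 3: points reducing to the node, for $n\ge4$.* It suffices to write such a point $z$ as $a\circ b$, with $a,b$ transversal and of smooth reduction. After an integral change of coordinates, $z=(1:0:\dots:0)$ and
$$f=X_0^2g_1+X_0g_2+g_3,\qquad g_1\ne0,\quad\bar g_1=0.$$
By (3), $\{\bar g_2=\bar g_3=0\}$ is a smooth complete intersection of dimension $n-3\ge1$. It is therefore geometrically integral and lies in no hyperplane. By Lang–Weil, it has an $\mathbb F_v$-point $\bar u$ outside the reduction of the hyperplane $\{g_1=0\}$.

By Hensel's lemma, $\bar u$ lifts to a solution $u$ of $g_3=g_1+g_2=0$. Then $g_1(u)\ne0$ and
$$f(s,u)=g_1(u)\,s(s-1).$$
The points $a=(0:u)$ and $b=(1:u)$ are as required. ∎

### 5.3. Fixed places

**Lemma 13.** *Let $v$ be any place, and let $\mathcal C_v\subset V(k_v)$ be a compact set of smooth forms. There is $\varepsilon>0$ with the following property. For all $f\in\mathcal C_v$ and $x,z\in X_f(k_v)$ there is $y_0\in X_f(k_v)$ such that every $y\in X_f(k_v)$ with $\operatorname{dist}_v(y,y_0)<\varepsilon$ is transversal to $z$ and satisfies $y\circ z\in\mathcal R_v(x)$.*

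*Proof.* The triples $(f,x,z)$, with $f$ smooth, $x$ a nonzero zero of $f$ and $z\in X_f$, form a smooth variety. Write $\sigma$ for all the parameters of $\Gamma$. Where $\Gamma$ is transversal to $z$, consider the map
$$(f,x,z,\sigma)\mapsto\big(f,x,z,\ z\circ\Gamma(f,x;\sigma)\big).$$
For each fixed triple it is dominant onto $X_f$. It is therefore a submersion at some $k_v$-rational $\sigma$.

Its image thus contains a neighbourhood of some point $(f,x,z,y_1)$ in the manifold of quadruples. That manifold submerses onto the manifold of triples. So a single $\varepsilon$ works for all triples near the given one. After normalising $x$, the triples with $f\in\mathcal C_v$ form a compact set, and the lemma follows. ∎

### 5.4. Proof of Theorem 3

Fix $\delta>0$, and put $S_0=\emptyset$ in case (a). Choose a finite set $S$ containing $S_0$, the archimedean places and the places too small for Lemma 12. By (E), we may take $S$ so large that $f\bmod v\notin Y$ for all $v\notin S$, outside a set of $f$ of upper density at most $\delta$.

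The discriminant locus has measure zero. So we may choose compact sets $\mathcal C_v$ of smooth forms such that $G(f)_v\in\mathcal C_v$ for all $v\in S$, outside a further proportion $\delta+o(1)$ of the $f$. Take an $\varepsilon$ that works in Lemma 13 for all $v\in S$, and apply Theorem 1 with this $S$ and $\varepsilon$.

Let $f$ avoid all three exceptional sets, and suppose that $X(\mathbb A_k)\ne\emptyset$. By Theorem 1 there is a point $x\in X(k)$. Let $\Sigma\supset S$ be any finite set of places; if $n=3$, assume that $\Sigma\setminus S$ contains no exceptional place. Let $z_v\in X(k_v)$ be given for $v\in\Sigma$.

For $v\in S$, apply Lemma 13 to $(x,z_v)$. Theorem 1 then provides a single $y\in X(k)$ such that, for all $v\in S$,
$$y\text{ is transversal to }z_v\quad\text{and}\quad y\circ z_v\in\mathcal R_v(x).\tag{4}$$
For $v\in\Sigma\setminus S$, perturb $z_v$ arbitrarily slightly so that it is transversal to $y$. Lemma 12 gives $\mathcal R_v(x)=X(k_v)$, so (4) holds at these places too.

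Hence, for each $v\in\Sigma$, there is a parameter $\sigma_v$ over $k_v$ with
$$z_v=y\circ\Gamma(f,x;\sigma_v).$$
By weak approximation in affine space, choose a parameter $\sigma$ over $k$ close to all the $\sigma_v$. Then $y\circ\Gamma(f,x;\sigma)\in X(k)$ is as close as we like to every $z_v$.

So the asserted density holds outside a proportion $2\delta+o(1)$ of the $f$. Since $\delta$ was arbitrary, Theorem 3 follows. ∎
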